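\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Quasi-Anosov diffeomorphisms of aspherical manifolds]
{Quasi-Anosov diffeomorphisms of tori and aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D05; 37D20}
\keywords{Quasi-Anosov, Hyperbolic Attractor, Aspherical Manifold, Convex Integration}

\begin{abstract}
Must a quasi-Anosov diffeomorphism of the torus $\T^n$ be Anosov? This
was known to hold for $n\le3$. We prove that it holds for $n=4$ and
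fails for every $n\ge6$. The case of $\T^5$ is left open.\par
For closed aspherical manifolds we find the exact threshold: all
quasi-Anosov diffeomorphisms of closed aspherical $n$-manifolds are
Anosov if and only if $n\le4$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is how much the topology of a manifold can
force hyperbolicity. A diffeomorphism $f$ of a closed manifold $M$ is
\emph{quasi-Anosov} if no nonzero tangent vector has a bounded orbit
under $Df$. Ma\~n\'e showed that these are the robustly expansive
diffeomorphisms \cite{mane75}. He also showed that they are the ones
obtained by restricting a diffeomorphism to a hyperbolic set that is a
closed submanifold \cite{mane77}. Hirsch had asked whether such a
restriction is always Anosov \cite{hirsch}, and Franks and Robinson
answered no, with an example on $\T^3\#\T^3$ \cite{FR}.

In that example an essential sphere separates an attractor from a
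repeller. This leaves the question of whether Hirsch's expectation is
correct on tori, where no such sphere is available. Rodriguez Hertz,
Ures and Vieitez proved in 2002 that it is correct on $\T^3$, and left
the higher dimensions open \cite{RHUV}. The question makes equal sense
for any \emph{aspherical} manifold, that is, one with contractible
universal cover. In this form we answer it in all dimensions.

\begin{teo}\label{t.aspherical}
Every quasi-Anosov diffeomorphism of a closed aspherical manifold of
dimension $n\le4$ is Anosov. For each $n\ge5$ there is a closed
aspherical $n$-manifold with a $C^\infty$ quasi-Anosov diffeomorphism
that is not Anosov.
\end{teo}

For tori we settle all dimensions but one.

\begin{teo}\label{t.tori}\
\begin{enumerate}
\item Every quasi-Anosov diffeomorphism of $\T^4$ is Anosov, and hence
topologically conjugate to a hyperbolic automorphism.
\item For each $n\ge6$ there is a $C^\infty$ quasi-Anosov
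diffeomorphism of $\T^n$ that is isotopic to a hyperbolic automorphism
and is not Anosov. It maps a closed ball into its interior.
\end{enumerate}
\end{teo}

We do not know what happens on $\T^5$. The $5$-manifold in Theorem
\ref{t.aspherical} is a $\T^3$-bundle over a surface of genus three.

Let us indicate why the dimension matters. In a quasi-Anosov
diffeomorphism, the dimension of the unstable bundle cannot decrease as
orbits travel from one basic set to another. In dimension four, a
non-Anosov example therefore has a codimension-one attractor or
repeller. If $M$ is aspherical, that set takes up all the topology, and
the remaining dynamics is confined to contractible regions. There the
invariant bundles turn out to be orientable, which contradicts the
Lefschetz formula (\S\ref{s.four}).

In dimension six there is room inside a ball for an attractor with a
non-orientable $3$-dimensional unstable bundle, together with a
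horseshoe whose $2$-dimensional unstable discs fill the loops of the
attractor (\S\ref{s.ball}). This ball can replace the sink of a
derived-from-Anosov diffeomorphism (\S\ref{s.proofs}). The
$5$-dimensional example is obtained by doubling (\S\ref{s.five}). In
both constructions the tangencies between stable and unstable manifolds
are removed at the end, by a general result that reduces their removal
to homotopy theory (Proposition \ref{p.h}). It replaces the explicit
twist of \cite{FR}, and its proof uses Gromov's convex integration
\cite{gromov}.

The closest earlier work is \cite{RHUV} and the description of the
$3$-dimensional case by Fisher and Rodriguez Hertz \cite{FRH}. The
remarks on $4$-manifolds in \cite{RHUV} concern the fundamental group,
and place no restriction on $\T^4$. Both papers exploit the presence of
a codimension-one attractor, as we do in \S\ref{s.four}, where the main
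tool is Plykin's theorem \cite{plykin80,plykin84}. Lemma \ref{l.saddle}
is a version of results of Grines and Zhuzhoma \cite{GZ} and of
\cite{FRH}. The way the homology of a torus is killed in \S\ref{s.ball}
is that of Cappell and Shaneson \cite{CS}.

\section{Basic definitions}\label{s.def}
Closed manifolds are assumed connected. The \emph{index} of a
hyperbolic set is the dimension of its unstable bundle. A quasi-Anosov
diffeomorphism satisfies Axiom A, has no cycles, and satisfies
\[T_xW^s(x)\cap T_xW^u(x)=\{0\}\qquad\forall x\in M.\]
It is Anosov if and only if all its basic sets have the same index
\cite{mane77}. Counting dimensions gives, for basic sets
$\Lambda,\Lambda'$,
\begin{equation}\label{e.mono}
W^u(\Lambda)\cap W^s(\Lambda')\ne\emptyset\quad\Longrightarrow\quad
\operatorname{index}\Lambda\le\operatorname{index}\Lambda',
\end{equation}
and the intersection is transversal when the indices agree. In
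particular there are no sinks or sources. A compact invariant set whose
orbits are all asymptotic, in both directions, to basic sets of a single
index is hyperbolic \cite{mane77,SS}.

We need \emph{DA-diffeomorphisms} \cite{smale,williamsDA}. Let
$L\in SL(n,\Z)$ be hyperbolic with exactly one eigenvalue inside the
unit circle, and suppose this eigenvalue is positive. Let $Q$ be a
nonempty finite set of fixed points. There is a $C^\infty$
diffeomorphism $h$ of $\T^n$, isotopic to $L$, whose non-wandering set
consists of a source at each point of $Q$ and a codimension-one
expanding attractor with basin $\T^n-Q$. It is obtained from $L$ by
pushing along the stable lines, and can be taken linear near $Q$. So in
a suitable constant frame $Dh$ is block triangular, and its diagonal
blocks are the unstable part of $L$ and a positive function.

A \emph{cocycle} over a diffeomorphism $f$ is a continuous vector bundle
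automorphism $\Phi$ of $TM$ covering $f$. Given a frame of $TM$, it is a
map $M\to GL(n,\R)$. We call $\Phi$ \emph{quasi-hyperbolic} on a compact
invariant set $K$ if no nonzero vector over $K$ has a bounded orbit. For
instance, this holds if $\Phi$ is block triangular and each diagonal
block is uniformly expanding or uniformly contracting over $K$. Let
$E^s$ and $E^u$ be the sets of vectors with bounded forward and backward
orbit, respectively. The following is standard.

\begin{lema}\label{l.open}
Quasi-hyperbolicity on $M$ is a $C^0$-open condition on $(f,\Phi)$, and
it implies that $E^s$ and $E^u$ are closed in $TM$.
\end{lema}
\begin{proof}
A nonzero bounded orbit contains, after scaling, a unit vector whose
iterates all have norm at most $2$. This property passes to limits,
which gives openness. Next, there is $C$ with $|\Phi^jv|\le C|v|$ for
all $v\in E^s$ and $j\ge0$. Otherwise there would be $v_m\in E^s$ and
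$j_m\to\infty$ with $|\Phi^jv_m|\le2|\Phi^{j_m}v_m|=2$ for all $j\ge0$,
and a limit of $\Phi^{j_m}v_m$ would have a bounded orbit. So $E^s$ is
closed, and likewise $E^u$.
\end{proof}

\section{Removing tangencies}\label{s.h}
\begin{defi}
A \emph{monotone filtration} for $f$ is a sequence of compact sets
$\emptyset=M_0\subset M_1\subset\dots\subset M_r=M$ with
$f(M_i)\subset\inte M_i$, such that the maximal invariant set $K_i$ of
$M_i-M_{i-1}$ is nonempty and hyperbolic of constant index $u_i$, and
$u_1>u_2>\dots>u_r$.
\end{defi}

\begin{prop}\label{p.h}
Let $f$ be a $C^\infty$ diffeomorphism of a closed $n$-manifold with a
monotone filtration, and let $K=\bigcup K_i$. Suppose there is a path of
cocycles $\Phi_s$ over $f$, $s\in[0,1]$, such that $\Phi_0=Df$, each
$\Phi_s$ is quasi-hyperbolic on $K$, and $\Phi_1$ is quasi-hyperbolic on
$M$. Then $f$ is isotopic to a $C^\infty$ quasi-Anosov diffeomorphism
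that agrees with $f$ near $K$ and has the same filtration. If $r\ge2$,
it is not Anosov.
\end{prop}

\begin{proof}
\emph{Step 1: we may suppose $\Phi_s=Df$ near $K$.} Let
$\eta_m:M\to[0,1]$ be continuous and vanish near $K$, and put
\[s_m=\frac1m\sum_{i=0}^{m-1}\eta_m\circ f^i.\]
Choose $\eta_m$ so that $s_m=1$ outside the $1/m$-neighborhood of $K$.
Then $s_m$ vanishes near $K$, and $|s_m\circ f-s_m|\le1/m$.

The cocycle $x\mapsto\Phi_{s_m(x)}(x)$ is quasi-hyperbolic on $M$ for
large $m$. If not, take unit vectors at points $x_m$ whose orbits are
bounded by $2$, and pass to a subsequence with $x_m\to x$ and
$s_m(x_m)\to s$. We get a nonzero bounded orbit of $\Phi_s$ over $x$.
But either $x\in K$ or $s=1$, a contradiction.

So there is a quasi-hyperbolic cocycle $\Phi=Df\circ G$, where $G$ is a
section of $GL(TM)$ homotopic to the identity with compact support in
$M-K$. By Lemma \ref{l.open} we may take $G$ smooth.

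\emph{Step 2: factoring $G$.} The orbit of a point outside $K$ starts
outside some $M_i$ and ends in its interior. So the point lies in a
coordinate ball $O$ such that, for some $a,b>0$,
\[f^{-a}(\bar O)\cap M_i=\emptyset,\qquad f^b(\bar O)\subset\inte M_i,\]
and $f^j(\bar O)\cap\bar O=\emptyset$ for $0<j\le a+b$. Hence no orbit
meets $\bar O$ twice. Cover the support of the homotopy by finitely many
such balls. These conditions persist under $C^0$-small perturbations of
$f$ supported in the balls, and so do the filtration and the sets $K_i$.
All perturbations below are taken that small.

Subdividing the homotopy and using a partition of unity, write $G$ as a
product of smooth sections close to the identity, each supported in one
ball. By the inverse function theorem, a matrix near $I$ is, uniquely
and smoothly, a product of $n$ matrices near $I$ of which the $i$-th
differs from $I$ only in the $i$-th column. Thus $G=G_1\cdots G_N$,
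where each factor has the form
\[I+w(x)\otimes dx_1,\qquad w_1>-1,\]
in suitably ordered coordinates on one of the balls, and $w$ has compact
support in that ball.

\emph{Step 3: absorbing one factor.} Write $G=G_1G'$, with $G_1$
supported in $O$. We find an arbitrarily $C^0$-small diffeomorphism
$\xi$, supported in $O$ and isotopic to the identity, such that the
cocycle $D(f\xi)\circ G'$ over $f\xi$ is quasi-hyperbolic on $M$. Doing
this $N$ times proves the proposition.

For $x\in\bar O$ put $V_x=G'_xE^u_x$ and $V'_x=(Df_x)^{-1}E^s_{f(x)}$,
where $E^u,E^s$ refer to $\Phi$. Since no orbit meets $O$ twice, the new
cocycle is quasi-hyperbolic exactly when
\begin{equation}\label{e.goal}
D\xi_x(V_x)\cap V'_{\xi(x)}=\{0\}\qquad\forall x\in O.
\end{equation}
The orbit of $x$ goes from some $K_j$ to some $K_i$ with $i<j$. As $E^u$
and $E^s$ are closed,
\[\dim V_x+\dim V'_x\le u_j+(n-u_i)\le n-1.\]
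Consider the sets
\[\mathcal R_x=\{v\in\R^n:\ v_1>-1,\quad
(I+v\otimes dx_1)V_x\cap V'_x=\{0\}\}.\]
Together they form an open subset of $\bar O\times\R^n$, and
$w(x)\in\mathcal R_x$. If $dx_1$ vanishes on $V_x$, then $\mathcal R_x$
is the whole half-space $v_1>-1$. Otherwise write $V_x=V_0\oplus\R e$
with $dx_1(V_0)=0$ and $dx_1(e)=1$. Then $V_0\cap V'_x=\{0\}$, and
$\mathcal R_x$ is the half-space minus the affine subspace
$-e+V_0+V'_x$, which has codimension at least two. In both cases
$\mathcal R_x$ is connected and its convex hull is the half-space, which
contains $0$.

The fundamental lemma of convex integration \cite{gromov,spring}
applies under exactly these conditions. It gives a smooth family of
$1$-periodic loops $\gamma(x,\cdot)$ in $\mathcal R_x$ with mean zero,
which vanish identically for $x$ near $\partial O$, where $w=0$. Set
\[\xi(x)=x+\frac1\nu\int_0^{\nu x_1}\gamma(x,t)\,dt.\]
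As $\nu\to\infty$ we have $\xi(x)=x+o(1)$ and
$D\xi_x=I+\gamma(x,\nu x_1)\otimes dx_1+o(1)$, uniformly in $x$. So for
large $\nu$ every convex combination of $\xi$ and the identity is a
local diffeomorphism equal to the identity near $\partial O$, and hence
a diffeomorphism of $O$. Finally, \eqref{e.goal} holds for large $\nu$
by compactness, since $V$ and $V'$ are closed.
\end{proof}

\section{Codimension-one attractors in aspherical 4-manifolds}\label{s.four}
In this section we prove:

\begin{prop}\label{p.four}
A quasi-Anosov diffeomorphism of a closed aspherical $4$-manifold is
Anosov.
\end{prop}

We first recall the structure of codimension-one attractors. See also
\cite{GZ} and \cite[\S4]{FRH}.

\begin{teo}[Plykin \cite{plykin80,plykin84}]\label{t.plykin}
Let $A$ be a mixing codimension-one expanding attractor of a
diffeomorphism $f$ of a closed $n$-manifold, $n\ge3$, with basin $B$.
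Let $\hat B=B$ if the stable foliation of $B$ is orientable, and let
$\hat B$ be the double cover that orients it otherwise.
\begin{enumerate}
\item A lift of $f$ to $\hat B$ is topologically conjugate to a
DA-diffeomorphism restricted to $\T^n-Q$, where $Q$ is its finite set of
periodic sources. All but finitely many stable manifolds become stable
lines of the corresponding automorphism $L$.
\item Suppose $\hat B=B$, and let $C$ be a component of $B-A$. There are
periodic points $p^\pm\in A$ such that $C$, minus one stable separatrix
of each, is the disjoint union of open stable arcs $(x,x')$. Here
$x\mapsto x'$ is a homeomorphism from $W^u(p^+)-p^+$ to $W^u(p^-)-p^-$.
\end{enumerate}
\end{teo}

When $\hat B=B$, let $T_0\subset B$ correspond to the complement in
$\T^n$ of small open balls around $Q$, chosen so that
$f(T_0)\subset\inte T_0$. Its boundary consists of bicollared spheres.

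\begin{lema}\label{l.top}
Suppose that $M$ is an orientable aspherical $4$-manifold. Then
$\hat B=B$, the group $\pi_1(B)=\Z^4$ injects in $\pi_1(M)$, and each
component of $M-\inte T_0$ is a compact contractible manifold bounded by
one sphere.
\end{lema}
\begin{proof}
Recall that $\pi_1(M)$ is torsion-free. Suppose $\hat B\ne B$, and let
$\iota$ be the covering involution. It extends to the end
compactification $\T^4$, and $\iota_*$ commutes with $L$. The
characteristic polynomial of $L$ is irreducible over $\Q$, because each
factor needs a root inside the unit circle. So the commutant of $L$ is a
field, and $\iota_*=\pm I$. If $\iota_*=I$, a lift of $\iota$ to $\R^4$
is at bounded distance from the identity, and so preserves the direction
of the stable lines. This is not the case, so $\iota_*=-I$.

Every element of $\pi_1(B)-\pi_1(\hat B)$ now has order two, since its
square is fixed by $-I$. These elements generate $\pi_1(B)$, so $B$
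lifts homeomorphically to the contractible cover $\tilde M$. Hence all
intersection numbers of $2$-cycles in $B$ vanish. But $\iota$ acts
trivially on $H_2(\hat B)=H_2(\T^4)$, so two classes with intersection
number $1$ in $\hat B$ project to classes with intersection number $2$.
This contradiction shows that $\hat B=B$.

By van Kampen's theorem $\pi_1(T_0)$ injects in $\pi_1(M)$, so the lifts
of $T_0$ to $\tilde M$ are unbounded. A lift of a boundary sphere of
$T_0$ bounds a compact region $\tilde\Delta\subset\tilde M$. This region
is contractible, by van Kampen's theorem and Mayer--Vietoris. It
contains no lift of $T_0$, so it is a component of the preimage of
$M-\inte T_0$. Its stabilizer is finite, hence trivial, and so it
projects homeomorphically to $M$.
\end{proof}

Now let $f$ be a quasi-Anosov diffeomorphism of a closed aspherical
$4$-manifold $M$, and suppose it is not Anosov. We may pass to finite
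covers and iterates, and will do so freely. So $M$ is orientable and the
basic sets are mixing. The indices lie in $\{1,2,3\}$ and are not all
equal. After replacing $f$ by $f^{-1}$ if necessary, some basic set has
index $3$. By \eqref{e.mono}, some attractor $A$ has index $3$. Since
$A\ne M$, it has empty interior, so it contains no stable arc and is an
expanding attractor. Let $B$ and $T_0$ be as above.

There is no other codimension-one attractor, and there is no
codimension-one repeller. Indeed, such a set would lie in the interior
of a contractible component of $M-\inte T_0$. Some iterate of any loop
in its basin would lie there too, contradicting the injectivity in Lemma
\ref{l.top}. By \eqref{e.mono}, it follows that all basic sets have
index $2$ or $3$.

Let $K_3$ be the union of the unstable manifolds of the basic sets of
index $3$. By \eqref{e.mono} it is a compact attracting set, and it is
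hyperbolic. So its unstable manifolds form a lamination.

\begin{lema}\label{l.saddle}
If $p\notin A$ is a periodic point of index $3$, then
$W^u(p)-p\subset B$.
\end{lema}
\begin{proof}
A chain of heteroclinic intersections leads from the basic set of $p$ to
an attractor. By \eqref{e.mono} these intersections are transversal and
the attractor is $A$. By the $\lambda$-lemma, $W^u(p)$ meets $B$. Hence
it meets one of the arcs $(x,x')$ in a component $C$ of $B-A$. Let $C^*$
be the union of the arcs of $C$, and let
\[\pi:W^u(p)\cap C^*\to W^u(p^+)-p^+\]
be the projection along them. We use the leaf topologies.

The map $\pi$ is a covering. Indeed, for $j$ large the arc $f^j[x,x']$
is short. So every unstable plaque of $K_3$ that meets it projects
homeomorphically, along stable arcs, onto one fixed small neighborhood
of $f^j(x)$. These plaques are disjoint and lie between the plaques of
$f^j(x)$ and $f^j(x')$. Applying $f^{-j}$ gives an evenly covered
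neighborhood of $x$.

Since $\R^3-0$ is simply connected, $\pi$ has a section $\sigma$, which
is an open embedding into $W^u(p)$. Let $Z$ be the complement in
$W^u(p^+)$ of an open disc around $p^+$. If $x\to\infty$ in $Z$, then
$\sigma(x)$ lies in higher and higher iterates of a fixed compact subset
of $B$, so it tends to $A$. Compact subsets of $W^u(p)$ stay away from
$A$, so $\sigma|_Z$ is proper. Thus $\sigma(Z)$ is a closed noncompact
subset of $W^u(p)\cong\R^3$ with compact frontier, and it contains the
exterior of a ball. Therefore $W^u(p)-B$ is bounded in $W^u(p)$. It is
also invariant under an iterate of $f$, so it equals $\{p\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.four}]
Let $\Delta$ be a component of $M-\inte T_0$. We may assume
$f^{-1}(\Delta)\subset\inte\Delta$. Then
$\Delta^\infty=\bigcup_{j\ge0}f^j(\Delta)$ is a contractible component
of $M-A$.

By Lemma \ref{l.saddle}, a periodic point of index $3$ outside $A$ has
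no homoclinic points. So there are finitely many of them, and their
unstable manifolds are disjoint copies of $\R^3$, properly embedded in
$M-A$. Cutting a contractible manifold along a properly embedded
contractible hypersurface leaves two contractible pieces, by van
Kampen's theorem and Mayer--Vietoris. So $\Delta^\infty-K_3$ has
finitely many components, all contractible. Let $Y$ be one of them. We
may assume $f(Y)=Y$.

Let $K$ be the set of points of $Y$ whose forward orbits do not tend to
$K_3$. It is a compact hyperbolic set of index $2$, and compact subsets
of $Y$ tend to $K$ under $f^{-j}$. Applying $f^{-j}$ to a contraction of
$K$ in $Y$, we see that $K$ contracts in each of its neighborhoods. So
$K$ is connected, and $E^s|_K$, which extends to a neighborhood, is
trivial. Hence $f^2$ preserves an orientation of $E^s|_K$, and all fixed
points of $f^{-2j}$ in $K$ have the same fixed point index.

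Take a compact manifold neighborhood $V\subset Y$ of $K$ with
$f^{-1}(V)\subset\inte V$. For large $j$ the map $f^{-2j}:V\to V$ is
null-homotopic. By the Lefschetz formula it has exactly one fixed point.
So $K$ contains exactly one periodic point, and the open set $Y$ is its
$2$-dimensional unstable manifold. This is absurd.
\end{proof}

\section{An example on an aspherical 5-manifold}\label{s.five}
From now on $P\in SL(3,\Z)$ has characteristic polynomial
\[\chi(t)=t^3+t^2-1.\]
It has one eigenvalue in $(0,1)$, and non-real eigenvalues
$\alpha,\bar\alpha$ with $|\alpha|>1$. In particular it has real powers
$P^t$, $t\in\R$.

\begin{prop}\label{p.five}
Some $\T^3$-bundle over the closed orientable surface of genus three has
a $C^\infty$ quasi-Anosov diffeomorphism that is not Anosov.
\end{prop}

\begin{proof}
\emph{One half.} Let $g$ be a DA-diffeomorphism of $\T^2$ as in
\S\ref{s.def}, with two sources $q_1,q_2$ and attractor $A_0$. Put
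$\Sigma_0=\T^2-\{q_1,q_2\}$. The set $\Sigma_0-A_0$ consists of two
annuli $S^1\times\R$, on which $g$ translates the second coordinate.

The action of $g$ is hyperbolic on
$H^1(\T^2;\Q)\subset H^1(\Sigma_0;\Q)$ and trivial on the quotient. So
there is an invariant primitive integral class whose values around the
punctures are $\pm d\ne0$. Let $\tilde\Sigma_0$ be the corresponding
infinite cyclic cover, with generating deck transformation $T$. Replace
$g$ by an iterate, so that a lift $\tilde g$ preserves each component of
the preimage of the annuli. Choose a smooth
$\vartheta:\tilde\Sigma_0\to\R$ with $\vartheta\circ T=\vartheta+1$. The
function $\psi=\vartheta\circ\tilde g-\vartheta$ descends to $\Sigma_0$.
Set
\[E=(\tilde\Sigma_0\times\T^3)/(T\times P),\qquad
f_0=\tilde g\times P^k,\]
where $k$ is a multiple of $d$ greater than $\max_{A_0}\psi$.

Frame $E$ by a constant eigenframe of $\T^2$, together with
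$P^\vartheta$ applied to a real Jordan basis of $P$. In this frame
\[Df_0=Dg\oplus P^{k-\psi}.\]
So the part $A$ of $E$ over $A_0$ is hyperbolic of index $3$. List the
three expanded directions first. Shrink the off-diagonal entry of $Dg$
and the rotation angle of $P^{k-\psi}$ to zero, and interpolate the
logarithms of the diagonal entries. This deforms $Df_0$ to
$\diag(2,2,2,\frac12,\frac12)$ through cocycles that are
quasi-hyperbolic on $A$.

\emph{The double.} Over the $i$-th annulus, $E$ is $Y_i\times\R$, where
$Y_i$ is the mapping torus of $P^{\pm d}$. Let $\varphi_t$ be its
suspension flow. Since $d$ divides $k$, there is an integer $j_i$ with
$f_0(y,r)=(\varphi_{j_i}y,r+1)$. The involution
\[J(y,r)=(\varphi_{-2j_ir}y,-r)\]
conjugates $f_0$ to $f_0^{-1}$ on $E-A$. Glue two copies of $E$ by $J$.
The result $M$ is the double of $E-\{r<0\}$. It is a $\T^3$-bundle over
a surface $\Sigma$ of genus three. It carries a diffeomorphism $f$,
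equal to $f_0$ on the first copy and to $f_0^{-1}$ on the second. The
first half of $M$ gives a monotone filtration, with $K_1=A$ of index $3$
and $K_2=R$, the second copy of $A$, of index $2$.

\emph{The homotopy.} All frames and cocycles below are invariant under
translations of the fibers, so their matrices are functions on $\Sigma$.
On the second copy take the above frame in reverse order. Change the
sign of one vector if necessary, so that the orientations agree. Over
$R$, the cocycle $Df$ then deforms quasi-hyperbolically to
$\diag(2,2,\frac12,\frac12,\frac12)$.

Over each circle $r=0$, the two frames differ by a constant matrix and
by $DJ$, which is a loop of reflections in co-oriented hyperplanes. The
space of such reflections is homotopy equivalent to $S^4$, so the loop
is null-homotopic. We can therefore join the two frames into a frame of
$M$, leaving them unchanged near $A\cup R$. In this frame define a
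cocycle over $f$ by
\[\Phi=\diag(2,2,\kappa,\tfrac12,\tfrac12),\]
where $\kappa>0$ equals $2$ near $A$ and $\frac12$ near $R$. It is
quasi-hyperbolic on $M$.

Let $\tilde G$ be the double cover of $GL^+(5,\R)$. It is $2$-connected.
Lift $\Phi$ to $\tilde G$ within the positive diagonal matrices. The map
$Df$ is null-homotopic on each copy of $\Sigma_0$. So it has lifts
$\lambda_1,\lambda_2$ on the two copies, and we choose them so that the
above deformations over $A$ and $R$ end at the lift of $\Phi$. On each
annulus, $\lambda_1$ and $\lambda_2$ differ by a constant central
element of order at most two. The annuli are invariant, so the lifts
$(\lambda_i\circ f)\lambda_i$ of $Df^2$ agree, and define a lift on all
of $\Sigma$.

Since $\tilde G$ is $2$-connected and $\Sigma\times[0,1]$ has dimension
three, the lifted homotopy from $Df^2$ to $\Phi^2$ over $A\cup R$
extends over $\Sigma$. Proposition \ref{p.h} now applies to $f^2$.
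\end{proof}

\section{An attractor of index three in a ball}\label{s.ball}
Fix $n\ge6$. We construct an embedding of the $n$-ball in its interior
whose limit sets lie in a hyperbolic attracting set of index $3$ and a
hyperbolic set of index $2$. Corners of manifolds are rounded when
needed.

\subsection{A solenoid}
We use the construction of Williams \cite{williams}. Let $m=n-4\ge2$.
Let $\varrho$ be the reflection of the unit disc $D^m$ in its first
coordinate, and let $D'$ be the disc of radius $\frac14$ about
$(\frac12,0,\dots,0)$. Define
\[N=\big([-1,1]\times D^m\ \cup\ [-2,2]\times D'\big)\big/\
(\pm2,y)\sim(\pm1,\varrho y),\]
with transition maps $(x,y)\mapsto(\pm3-x,\varrho y)$. Collapsing the
discs gives a train track $\tau$, which is a bar with a loop at each
end. Let $b$ and $c$ be the loops based at $0$ that go once around the
right and the left end. Words in which $b^{\pm1}$ and $c^{\pm1}$
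alternate are immersed paths in $\tau$. Let $\theta:\pi_1(N)\to\Z$ send
$b$ and $c$ to $1$. Let $\tilde N$ be the associated cover, with
generating deck transformation $T$.

The characteristic polynomial of both $P^{-1}$ and $\wedge^2P$ is
$\chi^*(t)=t^3-t-1$. The product $\chi(-t)\chi^*(-t)$ is positive for
$t\ge0$. By P\'olya's theorem \cite[\S2.24]{HLP}, for large $\nu$ all
the coefficients $a_i$ of
\[a(t)=(1+t)^\nu\chi(-t)\chi^*(-t)\]
are positive.

Choose two walks on $\Z$ from $0$ to $1$, each beginning with a step up
and ending with a step down. Both cross the edge $[i,i+1]$ exactly
$2a_i$ times for $i\ne0$. The first crosses $[0,1]$ exactly $2a_0+1$
times, and the second $2a_0-1$ times. Read the steps as exponents of
alternating letters. This gives words
\[\phi(b)=b\cdots b^{-1},\qquad\phi(c)=c\cdots c^{-1}.\]
They are realized by an expanding immersion $\phi:\tau\to\tau$, equal to
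$x\mapsto\frac32x$ on the bar. It preserves $\theta$.

Thicken $\phi$ to an embedding $g:N\to\inte N$ of the form
\[g(x,y)=(\phi(x),\gamma(x)+\eps y),\]
in charts continued along the image. This respects the identifications,
because both words have odd length. Since $m\ge2$, the curves
$(\phi,\gamma)$ can be made disjoint and embedded by general position.
At a vertex, we let the two branches move apart along the first
coordinate, in the order of their attaching discs. Then $g$ is injective
for small $\eps$. Let $\tilde g$ be the lift that fixes the lifted base
points of $\tau$.

Let $b_i,c_i$ be the lifts of $b,c$ from level $i$ to level $i+1$. Then
$H_1(\tilde N)$ is the free $\Z[t^{\pm1}]$-module on $\zeta=b_0-c_0$.
Suppose that the first walk crosses $[i,i+1]$ exactly $n_i$ times. It
leaves even levels along $b$ and odd levels along $c$. So in the lift of
$\phi(b)$, the coefficients of $b_i$ and $c_i$ have sum $\delta_{i0}$
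and difference $(-1)^in_i$. For $\phi(c)$ the roles of $b$ and $c$ are
exchanged. Hence
\begin{equation}\label{e.zeta}
\tilde g_*\zeta=a(-t)\,\zeta=(1-t)^\nu\chi(t)\chi^*(t)\,\zeta.
\end{equation}

\subsection{The attractor}
Let $h$ be a DA-diffeomorphism of $\T^3$ derived from $P$, with a single
source at $0$. On the bundle $(\tilde N\times\T^3)/(T\times h)$ over
$N$, consider the map
\[F=\tilde g\times h^k.\]
Let $U$ be the complement of an open tubular neighborhood of the zero
section. For large $k$ we have $F(U)\subset\inte U$, and
$A=\bigcap_jF^j(U)$ is hyperbolic of index $3$. The base has a handle
decomposition with indices at most $1$, and the fiber has one with
indices at most $2$. So the $n$-manifold $U$ has one with indices at
most $3$.

\begin{lema}\label{l.homology}
The group $H_1(U)$ is free on $b$ and $c$, and $F_*=0$ on $H_i(U)$ for
$i\ge2$.
\end{lema}
\begin{proof}
Put $V_i=H_i(\T^3-0)$. Then $h_*$ is $1$, $P$ and $\wedge^2P$ on $V_0$,
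$V_1$ and $V_2$, and the other $V_i$ vanish. The cyclic cover of $U$ has
$i$-th homology group
\[V_i\ \oplus\ \Z[t^{\pm1}]\zeta\otimes V_{i-1},\]
and the deck transformation acts as $h_*\oplus(t\otimes h_*)$. Since
$\chi(1)=1$ and $\chi^*(1)=-1$, the map $h_*-1$ is invertible on $V_1$
and $V_2$. The map $t\otimes h_*-1$ is injective, with cokernel
$V_{i-1}$, on which $t$ acts as $h_*^{-1}$. The Wang sequence gives the
first claim, and $H_i(U)=V_{i-1}$ for $i\ge2$. By \eqref{e.zeta}, $F$
acts on this group as $a(-h_*^{-1})h_*^k$, which is zero by the
Cayley--Hamilton theorem.
\end{proof}

We also need to know $DF$ up to homotopy. Choose a smooth
$\vartheta:\tilde N\to\R$ with $\vartheta\circ T=\vartheta+1$, and put
$\psi=\vartheta\circ\tilde g-\vartheta$, a function on $N$. The
coordinate frame $(\partial_x,\partial_{y_1},\dots,\partial_{y_m})$
continues to all of $\tilde N$, and $T$ changes the signs of its first
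two vectors. Define a frame $\mathcal E=(e_1,\dots,e_n)$ of $U$ as
follows.
\begin{itemize}
\item The vector $e_n$ spans the stable lines of $P$ in the fiber.
\item The vectors $e_1,e_2$ are tangent to the fiber. Modulo $e_n$ they
are $\alpha^\vartheta$ and $i\alpha^\vartheta$, where the unstable plane
of $P$ is identified with $\mathbb C$.
\item The pair $(e_3,e_4)$ is $(\partial_x,\partial_{y_1})$ rotated by
the angle $-\pi\vartheta$.
\item The remaining vectors are $\partial_{y_2},\dots,\partial_{y_m}$.
\end{itemize}
Let $\Pi=\langle e_1,e_2\rangle$, and let $R_t$ denote the rotation by
$t$ in $\langle e_3,e_4\rangle$. The line
$\ell=\R\,R_{\pi\vartheta}e_3$ is well defined on $U$. Let $S(x)$ be
multiplication by $2$ on $\Pi\oplus\ell(x)$, and by $\frac12$ on the
orthogonal complement.

In the coordinate frame, $D\tilde g$ is triangular with positive
diagonal. Along the fiber, $DF$ is block triangular, with blocks
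$\alpha^{k-\psi}$ and a positive function. The same deformation as in
\S\ref{s.five} therefore joins $DF$ to
\begin{equation}\label{e.model}
\Psi(x)=S(Fx)\,R_{\pi\psi(x)}
\end{equation}
on $U$, through cocycles that are quasi-hyperbolic on $A$. In particular
$DF:U\to GL^+(n,\R)$ is null-homotopic.

\subsection{The horseshoe}
We have $\pi_1(U)=\Z^3\rtimes\langle b,c\rangle$, and $F$ acts on the
free factor as $\phi$. Put $z=bc^{-1}$. Attach $2$-handles $H_b$ and
$H_z$ to $U$, along curves representing $b$ and $z$, with the framings
for which $\mathcal E$ extends. Each handle is a copy of
$D^2\times D^{n-2}$. The resulting manifold $W$ has fundamental group
$\Z^3/(P-I)\Z^3=0$. By Lemma \ref{l.homology}, the inclusion gives
$H_i(W)=H_i(U)$ for $i\ge2$.

We extend $F$ over the handles in the manner of Shub and Sullivan
\cite{ShS}. The normal closure of $z$ in $\langle b,c\rangle$ is
$\ker\theta$. So $\phi(z)$ is a product of conjugates of $z^{\pm1}$, and
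$\phi(b)$ is $b$ times such a product. Since $F(U)$ has a spine of
codimension at least three, these relations hold in the fundamental
group of $U-\inte F(U)$. They give two planar surfaces there, joining
the images of the attaching circles to parallel copies of the attaching
circles. By general position the surfaces are disjoint and embedded.
Cap them with parallel copies of the cores of the handles. We obtain two
disjoint discs in $W-\inte F(U)$.

The normal framings given by $F$ along the boundaries extend over these
discs. Indeed, the obstruction lies in $\pi_1SO(n-2)=\pi_1SO(n)$, and it
vanishes because $DF$ is null-homotopic and $\mathcal E$ extends over
$W$. Mapping the handles onto thin neighborhoods of the discs, we get an
orientation-preserving embedding $F:W\to\inte W$ with the following
properties.
\begin{itemize}
\item There are finitely many disjoint blocks
$\beta_i=\delta_i\times D^{n-2}$ in the handles, with
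$\delta_i\subset\inte D^2$ a round disc, and
$F(W-\bigcup\beta_i)\subset\inte U$.
\item $F$ maps $\beta_i$ into a handle, as the product of a similarity
of $\delta_i$ onto $D^2$ and a contracting similarity of $D^{n-2}$.
\item Call $\beta_i$ \emph{negative} if the first of these similarities
reverses orientation. Then all negative blocks are mapped into $H_z$.
\end{itemize}
The maximal invariant set $\Lambda$ of $W-U$ is thus a nonempty, totally
disconnected hyperbolic set of index $2$.

\begin{lema}\label{l.ball}
The manifold $W$ embeds in $\R^n$ so that $F$ extends to a
diffeomorphism of $\R^n$, and there are a smooth closed ball $D$ and
$j\ge1$ with
\[F^j(D)\subset W\subset\inte D.\]
\end{lema}
\begin{proof}
Let $X$ be the direct limit of $W\to W\to\cdots$ under $F$. It is an
open manifold, $F$ extends to a diffeomorphism of $X$, and
$X=\bigcup_iF^{-i}(W)$. It is simply connected, and it is acyclic by
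Lemma \ref{l.homology}. So it is contractible. Each $F^{-i}(W)$ has a
spine of codimension at least three, so its complement is connected and
simply connected. By Stallings' theorem \cite{stallings}, a contractible
open manifold of dimension at least five that is simply connected at
infinity is diffeomorphic to Euclidean space. Take any large ball $D$.
\end{proof}

\subsection{A model for the derivative}
We extend the matrix function $\Psi$ of \eqref{e.model} to $W$. Extend
$\psi$ continuously to $W$. Since $\theta(z)=0$, the line
$\ell\subset\langle e_3,e_4\rangle$ extends to $U\cup H_z$. Modify $S$
outside $F(U)$, by lowering its eigenvalue on $\ell$ to $\frac12$ near
$\partial U$. Then extend it to the handles by
$\diag(2,2,\frac12,\dots,\frac12)$.

Enlarge each negative block slightly, to $\delta_i'\times D^{n-2}$. On
this ball the line $\ell(Fx)$ is defined and can be oriented. Let
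$\rho(x)$ be a rotation of the plane $\R e_2\oplus\ell(Fx)$, by an angle
that is $\pi$ on $\beta_i$ and $0$ near
$\partial\delta_i'\times D^{n-2}$. Elsewhere let $\rho=I$. Define
\[\Psi(x)=S(Fx)\,\rho(x)\,R_{\pi\psi(x)},\qquad x\in W.\]

\begin{lema}\label{l.psi}
Use any frame of $W$ that agrees with $\mathcal E$ on $U$.
\begin{enumerate}
\item $\Psi=2\oplus\Psi'$, where $\Psi':W\to GL^+(n-1,\R)$ is
null-homotopic.
\item $\Psi$ has no nonzero bounded orbit over a full orbit of $F$
in $W$.
\item Over $A\cup\Lambda$, the cocycle $DF$ is homotopic to $\Psi$
through quasi-hyperbolic cocycles.
\end{enumerate}
\end{lema}
\begin{proof}
The rotations fix $e_1$, their angles are real-valued functions, and $S$
is positive definite. This gives (1).

On the blocks, $\Psi$ preserves $\Pi$ and $\Pi^\perp$, and multiplies
their lengths by $2$ and $\frac12$. If $x$ is in a handle but in no
block, then $Fx\in U$ and $\Psi(x)\Pi\subset\Pi\oplus\ell(Fx)$. On $U$,
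the cocycle preserves $\Pi\oplus\ell$ and doubles its lengths. Now (2)
is clear for orbits in $A$. Any other full orbit stays in the blocks in
the far past. There a bounded orbit of $\Psi$ must lie in $\Pi$, and
then it grows exponentially in the future unless it is zero.

We have proved (3) over $A$. As $\Lambda$ is totally disconnected, the
frame over $\Lambda$ can be deformed to the product frame of the
handles. This changes the matrix of $DF$ only by conjugacies. Then $DF$
and $\Psi$ are both block diagonal, with a conformal expansion on $\Pi$
and a conformal contraction on $\Pi^\perp$. Both have positive
determinant, and both reverse the orientation of $\Pi$ exactly on the
negative blocks. So at each point they lie in the same component of the
space of such matrices. Total disconnectedness again gives the homotopy.
\end{proof}

\section{Proof of Theorems \ref{t.aspherical} and \ref{t.tori}}\label{s.proofs}
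\begin{proof}[Proof of Theorem \ref{t.tori}]
Item (1) follows from Proposition \ref{p.four} and the theorem of Franks
and Manning \cite{franks,manning}.

For (2), let $L$ be the square of the companion matrix of $t^n-3t+1$. By
Rouch\'e's theorem it is hyperbolic, with exactly one eigenvalue inside
the unit circle. Let $f_1$ be the inverse of a DA-diffeomorphism derived
from $L$ with one source. Its non-wandering set consists of a sink and a
repeller $R$ of index $1$.

Identify the ball $D$ of Lemma \ref{l.ball}, preserving orientation,
with a ball around the sink such that $f_1(D)\subset\inte D$. Both $f_1$
and $F^j$ embed $D$ in its interior and preserve orientation. By the
disc theorem, we may compose $f_1$ with an isotopy supported in
$\inte D$ to obtain a diffeomorphism $f$ with $f|_D=F^j$. Then
\[U\subset D\subset\T^n\]
is a monotone filtration for $f$. Its invariant sets are $A$, $\Lambda$
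and $R$, of indices $3$, $2$ and $1$. It remains to verify the
hypothesis of Proposition \ref{p.h}.

\emph{The frame.} Start with a constant frame of $\T^n$ whose first
vector spans the stable line of $L$. The pull-back of $\mathcal E$ by
$F^j:D\to W$ is a frame of the ball $D$, so it is homotopic to the
constant one. On $U$ it is also homotopic to $\mathcal E$, because $DF$
is null-homotopic there. So we can deform the constant frame, inside
$\inte D$, to one that equals $\mathcal E$ on $U$. With this frame we
regard cocycles over $f$ as maps to $G=GL^+(n,\R)$.

\emph{The end of the path.} On $W$ let
$\Phi_1(x)=\Psi(F^{j-1}x)\cdots\Psi(x)$. By Lemma \ref{l.psi}(1), it
extends to a map $\Phi_1=2^j\oplus\Phi'$ on $\T^n$ that is homotopic to
the constant $2^j\oplus\frac12I$ relative to $\T^n-\inte D$. An orbit of
$f$ either lies in $W$, where Lemma \ref{l.psi}(2) applies, or lies
outside $D$ in the far past. In the second case $e_1$ grows in the
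future, while the invariant complement $e_1^\perp$ grows in the past. So
$\Phi_1$ is quasi-hyperbolic on $\T^n$.

\emph{The path.} As a map to $G$, the derivative $Df$ is homotopic,
relative to $R$, to the matrix of $Df_1$ in the constant frame. That
matrix is block triangular, so it deforms to $2^j\oplus\frac12I$ through
cocycles that are quasi-hyperbolic on $R$. We obtain a path $\Phi^*_s$
from $Df$ to $\Phi_1$ that is quasi-hyperbolic on $R$.

Over $A\cup\Lambda$, Lemma \ref{l.psi}(3) gives a second path with the
same ends, consisting of quasi-hyperbolic cocycles. The pointwise
quotient of the two paths is a map
\[\omega:A\cup\Lambda\to\Omega G\]
to the based loop space. This space is an absolute neighborhood retract.
It has two components, and they are simply connected because
$\pi_2G=0$. On the open and closed set where $\omega$ lies in the
nontrivial component, we append to the second path a full rotation of
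$\Pi$. This preserves quasi-hyperbolicity, since over $A\cup\Lambda$ the
cocycle $\Phi_1$ preserves $\Pi^\perp$ and expands $\Pi$ conformally. So
we may assume that $\omega$ maps to the trivial component.

Then $\omega$ is null-homotopic on the totally disconnected set
$\Lambda$. From $A$ it extends to $F^i(U)$ for some $i$. By simple
connectivity it extends further over the two $2$-handles of $F^i(W)$.
Since
\[A\subset F^{i+j}(D)\subset F^i(W)\]
and $F^{i+j}(D)$ is a ball, $\omega$ is null-homotopic on $A$ as well.

By the homotopy extension property we can now deform $\Phi^*_s$, keeping
its ends and its restriction to $R$, until it agrees with the second
path over $A\cup\Lambda$. Proposition \ref{p.h} gives a quasi-Anosov
diffeomorphism that is not Anosov. It is isotopic to $L^{-1}$ and maps
$D$ into its interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.aspherical}]
There are no sinks or sources, so the circle has no quasi-Anosov
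diffeomorphism, and on a surface all indices equal $1$. In dimension
three, pass to the orientable cover. By \cite[Theorem 1.1]{FRH} it is a
connected sum of $3$-tori and copies of $S^2\times S^1$. Being
aspherical, it is $\T^3$, and the diffeomorphism is Anosov by
\cite{RHUV}. Dimension four is Proposition \ref{p.four}.

The manifold of Proposition \ref{p.five} is aspherical, because its base
and fiber are. This gives the example for $n=5$, and Theorem
\ref{t.tori}(2) gives the examples for $n\ge6$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CS} S. Cappell and J. Shaneson, \emph{Some new four-manifolds},
Ann. of Math. 104 (1976), 61--72.
\bibitem{FRH} T. Fisher and M. Rodriguez Hertz, \emph{Quasi-Anosov
diffeomorphisms of 3-manifolds}, Trans. Amer. Math. Soc. 361 (2009),
3707--3720.
\bibitem{franks} J. Franks, \emph{Anosov diffeomorphisms on tori},
Trans. Amer. Math. Soc. 145 (1969), 117--124.
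\bibitem{FR} J. Franks and C. Robinson, \emph{A quasi-Anosov
diffeomorphism that is not Anosov}, Trans. Amer. Math. Soc. 223 (1976),
267--278.
\bibitem{GZ} V. Grines and E. Zhuzhoma, \emph{On structurally stable
diffeomorphisms with codimension one expanding attractors}, Trans. Amer.
Math. Soc. 357 (2005), 617--667.
\bibitem{gromov} M. Gromov, \emph{Partial differential relations},
Springer, 1986, \S2.4.
\bibitem{HLP} G. Hardy, J. Littlewood and G. P\'olya,
\emph{Inequalities}, Cambridge Univ. Press, 1952.
\bibitem{hirsch} M. Hirsch, \emph{On invariant subsets of hyperbolic
sets}, Essays on topology and related topics, Springer, 1970, 126--135.
\bibitem{mane75} R. Ma\~n\'e, \emph{Expansive diffeomorphisms}, Lecture
Notes in Math. 468, Springer, 1975, 162--174.
\bibitem{mane77} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and
hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977), 351--370.
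\bibitem{manning} A. Manning, \emph{There are no new Anosov
diffeomorphisms on tori}, Amer. J. Math. 96 (1974), 422--429.
\bibitem{plykin80} R. Plykin, \emph{Hyperbolic attractors of
diffeomorphisms}, Russian Math. Surveys 35:3 (1980); \emph{the
non-orientable case}, ibid. 35:4 (1980).
\bibitem{plykin84} R. Plykin, \emph{On the geometry of hyperbolic
attractors of smooth cascades}, Russian Math. Surveys 39:6 (1984),
85--131.
\bibitem{RHUV} J. Rodriguez Hertz, R. Ures and J. Vieitez, \emph{On
manifolds supporting quasi-Anosov diffeomorphisms}, C. R. Acad. Sci.
Paris 334 (2002), 321--323.
\bibitem{SS} R. Sacker and G. Sell, \emph{Existence of dichotomies and
invariant splittings for linear differential systems I}, J. Differential
Equations 15 (1974), 429--458.
\bibitem{ShS} M. Shub and D. Sullivan, \emph{Homology theory and
dynamical systems}, Topology 14 (1975), 109--132.
\bibitem{smale} S. Smale, \emph{Differentiable dynamical systems}, Bull.
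Amer. Math. Soc. 73 (1967), 747--817.
\bibitem{spring} D. Spring, \emph{Convex integration theory},
Birkh\"auser, 1998.
\bibitem{stallings} J. Stallings, \emph{The piecewise-linear structure
of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962), 481--488.
\bibitem{williams} R. Williams, \emph{One-dimensional non-wandering
sets}, Topology 6 (1967), 473--487.
\bibitem{williamsDA} R. Williams, \emph{The ``DA'' maps of Smale and
structural stability}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc.,
1970, 329--334.
\end{thebibliography}
\end{document}
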